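\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,mathrsfs}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IRR}{\mathscr{R}}
\newcommand{\ISS}{\mathscr{S}}
\newcommand{\pa}{/\!/}
\newcommand{\Id}{{\rm d}}
\newcommand{\ddb}{\mathrm{i}\partial\overline{\partial}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ve}{\mathrm{v}}
\newcommand{\eop}{\hfill$\blacksquare$\vspace{2mm}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}
\title{On the Betti numbers of K\"ahler manifolds with a lower bisectional curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
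\maketitle

\begin{abstract}
We prove that the total Betti number of a compact K\"ahler manifold is bounded in terms of its dimension, its diameter and a lower bound on its holomorphic bisectional curvature. Neither a lower volume bound nor an upper curvature bound is assumed, so this is the K\"ahler counterpart of Gromov's Betti number theorem, for real coefficients. The proof estimates the Hodge norm of the diagonal, by concentrating a K\"ahler form along it and regularizing this form with a covariant Feynman-Kac formula. We obtain the same bound for cohomology with flat unitary coefficients, as well as a bound for the cup product.
\end{abstract}

\section{Setting and notation}

Let $(M,J,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$, with volume $V=\int_M\omega^n/n!$, geodesic distance $\Id(x,y)$ and open balls $\mathrm{K}_r(x)$. We write $\Id x$ for the volume measure and $T_x:=T^{1,0}_xM$. A real $(1,1)$-form $\eta=\mathrm{i}\sum\eta_{j\bar k}\Id z^j\wedge\Id\bar z^k$ is identified with the Hermitian form $\eta(\xi)=\sum\eta_{j\bar k}\xi^j\bar\xi^k$. We set $|\xi|^2:=\omega(\xi)$, and $\tr\eta$, $\det\eta$ are taken relative to $\omega$.

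We abbreviate $R(\xi,\zeta):=R(\xi,\bar\xi,\zeta,\bar\zeta)$ for the curvature tensor. For unit vectors this is the bisectional curvature of the corresponding complex lines. \emph{Throughout, $\kappa\geq 0$ and $D>0$ are numbers such that}
\begin{align}
R(\xi,\zeta)\geq-\kappa|\xi|^2|\zeta|^2\ \text{ for all $x\in M$, $\xi,\zeta\in T_x$},\qquad \mathrm{diam}(M)\leq D.\label{bk}
\end{align}
If $\eta$ is a Hermitian form on $T_x$ and $(e_a)$ is a unitary basis which diagonalizes it, we define a Hermitian form $\IRR\eta$ by
\begin{align}
\IRR\eta(\zeta):=\sum_{a=1}^n\big(R(\zeta,e_a)+\kappa|\zeta|^2\big)\eta(e_a).\label{defR}
\end{align}
The map $\IRR$ is a tensor contraction, hence linear, and by (\ref{bk}) it preserves nonnegativity.

Let $X:=M\times M$, with projections $\pi_1,\pi_2$, forms $\omega_j:=\pi_j^*\omega$ and diagonal embedding $\delta:M\to X$. Determinants on $X$ are taken relative to $\omega_1+\omega_2$.

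The letters $c,C$ denote positive constants that depend \emph{only on $n$}, while $C_M$ may depend on $(M,J,\omega,\kappa)$. All three may change from line to line. The phrase ``for small $t$'' means for $0<t\leq t_0$, where $t_0$ depends only on $(M,J,\omega,\kappa)$.

Let $P_t=\mathrm{e}^{t\Delta/2}$ be the heat semigroup on functions and $p_t(x,y)$ its kernel. For small $t$ we have \cite{LY}
\begin{align}
ct^n\leq\vol(\mathrm{K}_{\sqrt t}(x))\leq Ct^n,\qquad \frac{c}{t^{n}}\mathrm{e}^{-C\Id(x,y)^2/t}\leq p_t(x,y)\leq \frac{C}{t^{n}}\mathrm{e}^{-c\,\Id(x,y)^2/t}.\label{gauss}
\end{align}
Finally, $B(y)$ is a Brownian motion in $M$ starting from $y$, with stochastic parallel transport $\pa_s:T_y\to T_{B_s(y)}$. The damped parallel transport is $W_s:=\pa_s\mathscr{V}_s$, where
\[
\frac{\Id}{\Id s}\mathscr{V}_s=-\frac12\big(\pa_s^{-1}\Ric(B_s(y))\pa_s\big)\mathscr{V}_s,\qquad\mathscr{V}_0=\mathbf{1}.
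\]
As $M$ is compact, $\|W_s-\pa_s\|\leq C_Ms$ for $s\leq1$.

\section{Main results}

We write $b_k(M)$ for the real Betti numbers. If $E\to M$ is a Hermitian vector bundle with a flat unitary connection, then $H^k(M,E)$ denotes its de Rham cohomology. Our main result is:

\begin{Theorem}\label{main}
There is a constant $C(n)$ such that every compact connected K\"ahler manifold of complex dimension $n$ with (\ref{bk}) satisfies
\[
\sum_{k=0}^{2n}b_k(M)\leq C(n)\cosh(\sqrt\kappa D)^{4n}.
\]
More generally, for every flat unitary bundle $E\to M$,
\[
\sum_{k=0}^{2n}\dim H^k(M,E)\leq C(n)\cosh(\sqrt\kappa D)^{4n}\,\mathrm{rank}(E).
\]
\end{Theorem}

\begin{Remark}{\rm
1. Gromov \cite{Gr} bounded the total Betti number of a closed Riemannian manifold in terms of the dimension, the diameter and a lower bound on the sectional curvature. A lower Ricci bound is not sufficient for this \cite{SY}. On K\"ahler manifolds, a lower bisectional bound lies between these two conditions. As far as we know, the question whether it is sufficient has been open in every dimension $n\geq3$. Gromov's proof rests on Toponogov's theorem, which is not available under (\ref{bk}).\vspace{1mm}

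2. Under (\ref{bk}), the Weitzenb\"ock term is bounded from below on $(p,0)$-forms and on $(1,1)$-forms \cite{GK}. The quantitative Bochner technique of Li and Gallot (see \cite{Be}) therefore bounds $h^{p,0}$ and $h^{1,1}$, which settles $n\leq2$. The estimates for general Hodge numbers in \cite{PW}, \cite{BNPSW} require conditions on the eigenvalues of the K\"ahler or the Calabi curvature operator.\vspace{1mm}

3. If one also fixes a \emph{lower volume bound}, then a bound on the Betti numbers follows from the Ricci flow smoothing of Bamler, Cabezas-Rivas and Wilking \cite{BCW}. We refer to \cite{Liu2}, \cite{LT}, \cite{Lo} for the structure theory in this noncollapsed situation. The case $\kappa=0$ follows from Mok's classification \cite{Mok}, and Fang \cite{Fa} has studied small $\kappa D^2$ under an upper curvature bound. Theorem \ref{main} allows arbitrary collapse.\vspace{1mm}

4. The exponential dependence on $\sqrt\kappa D$ cannot be avoided. There are closed hyperbolic surfaces of arbitrarily large genus $g$ with diameter $O(\log g)$ \cite{BCP}. A product of $n$ of them satisfies (\ref{bk}) with $\kappa=1$, $D=O(\log g)$ and has total Betti number $(2g+2)^n$.\vspace{1mm}

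5. Gromov's theorem holds over every field. Our proof uses Hodge theory and gives no information in positive characteristic.}
\end{Remark}

\begin{Corollary}
For fixed $n$ and $\kappa D^2$, only finitely many Hodge diamonds occur among the manifolds with (\ref{bk}). Moreover, an $N$-sheeted covering of such a manifold has total Betti number at most $C(n)\cosh(\sqrt\kappa D)^{4n}N$.
\end{Corollary}

{\it Proof.} The first claim follows from the Hodge decomposition. For the second one, let $E$ be the direct image of the trivial line bundle under the covering map. \eop

The diameter enters our proof only through the following invariant of the class $[\omega]$.

\begin{Definition}
For an $\omega$-plurisubharmonic function $\psi\not\equiv-\infty$ on $M$ let
\[
\nu(\psi,x):=\sup\big\{\lambda\geq0\ \big|\ \psi\leq\lambda\log\Id(x,\bullet)^2+O(1)\text{ near $x$}\big\}
\]
be its Lelong number at $x$. We set $\Lambda:=\sup_{\psi,x}\nu(\psi,x)$ and $L:=1+\kappa\Lambda$.
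\end{Definition}

\begin{Lemma}\label{lelong}
{\rm a)} One has $0<\Lambda<\infty$ and $L\leq\cosh(\sqrt\kappa D)$.\vspace{1mm}

{\rm b)} For small $t$, every smooth closed $(1,1)$-form $\eta\geq0$ in the class $[\omega]$ satisfies $P_t(\tr\eta)\leq C\Lambda/t$ on $M$.
\end{Lemma}

This lemma is proved in section \ref{appA}.

By a \emph{Thom form of the diagonal} we mean a smooth closed $2n$-form $\Theta$ with compact support in a tube $U=\{(x,y)\,|\,\Id(x,y)<r\}$, where $r$ is smaller than the injectivity radius, such that
\begin{align}
\int_Uu\wedge\Theta=\int_M\delta^*u\quad\text{ for all closed $2n$-forms $u$ on $U$.}\label{thom}
\end{align}
We will deduce theorem \ref{main} from:

\begin{Theorem}\label{key}
There are a number $1\leq a\leq CL$, a K\"ahler form $\Omega$ on $X$ in the class $a[\omega_1+\omega_2]$, and a Thom form $\Theta$ of the diagonal such that
\[
|\Theta|_\Omega\leq\frac{CL^n}{V}\quad\text{ everywhere on $X$.}
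\]
\end{Theorem}

{\it Proof of theorem \ref{main}.} Since $(X,\Omega)$ has volume $a^{2n}V^2$, the $\mathsf{L}^2$-norm of $\Theta$ satisfies $\|\Theta\|^2_\Omega\leq CL^{4n}$.

Let $\alpha_1,\dots,\alpha_b$ be an $\mathsf{L}^2$-orthonormal basis of the $E$-valued harmonic forms on $M$, each of pure degree. With $\bar*$ the conjugate linear Hodge star, the $\bar*\alpha_j$ are orthonormal harmonic forms with values in $E^*$. Thus
\[
u:=\sum_{j=1}^b\pi_1^*\alpha_j\wedge\pi_2^*(\bar*\alpha_j)
\]
is a $2n$-form with values in the flat unitary bundle $\pi_1^*E\otimes\pi_2^*E^*$, which is harmonic with $\|u\|^2=b$ for the metric $\omega_1+\omega_2$. As $2n$ is the middle degree of $X$, the same holds for $a(\omega_1+\omega_2)$. By proposition \ref{facts} a), the $\Omega$-harmonic form $u'$ in the class of $u$ also has $\|u'\|_\Omega^2=b$.

The contraction $E\otimes E^*\to\IC$ along the diagonal extends to a parallel homomorphism $\iota$ on $U$, of norm $\sqrt{\mathrm{rank}(E)}$. By (\ref{thom}) and Cauchy-Schwarz,
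\[
b=\int_M\delta^*(\iota u)=\int_M\delta^*(\iota u')=\int_U\iota u'\wedge\Theta\leq\sqrt{\mathrm{rank}(E)\,b}\ \|\Theta\|_\Omega.
\]
Hence
\begin{align}
\sum_k\dim H^k(M,E)=b\leq C(1+\kappa\Lambda)^{4n}\,\mathrm{rank}(E),\label{sharper}
\end{align}
and lemma \ref{lelong} a) completes the proof. \eop

\begin{Remark}\label{plan}{\rm
1. The idea of bounding the dimension of cohomology through the diagonal and Hodge norms on the square is taken from K. Xu \cite{Xu}, who works with projective manifolds and a nef class on a modification of the square. A related rank bound appears in section 4.4 of \cite{UI}. No results of these papers are used here.\vspace{1mm}

2. We outline the proof of theorem \ref{key}. The difficulty is that a collapsed $M$ can be small in some directions and large in others, and that its curvature can be huge in the small directions. We will not try to identify these directions. Instead, we fix a tube of tiny radius $\sqrt t$ and attach to each closed nonnegative $(1,1)$-form on $X$ a Hermitian form $q$ on $M$, which measures its size across the tube. Regularizing the form with the heat flow costs only a multiple of $\kappa\Lambda$ in positivity (proposition \ref{heat}). At the same time it \emph{gains} the curvature term $\IRR q$ (proposition \ref{lower}). This gain is what controls the curvature terms of the standard Thom form, whose norm then turns out to be at most $C/\det q$. It remains to arrange $\det q\geq cV/L^n$ at every point (proposition \ref{conc}).\vspace{1mm}

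3. Regularization with a loss given by a curvature bound times Lelong numbers goes back to Demailly \cite{De1}. The heat flow on nonnegative $(1,1)$-forms has been studied for $\kappa=0$ by Ni and Tam \cite{NT}. Concentrating mass along the diagonal by means of Yau's theorem is a technique of Demailly and P\u{a}un \cite{DP}. Chiose \cite{Ch} and Popovici \cite{Po} combine Monge-Amp\`ere equations with Hahn-Banach duality, as we do in proposition \ref{conc}.}
\end{Remark}

We now carry out this plan. A real $(1,1)$-form $\Phi$ on $X$ is a family of Hermitian forms $\Phi(x,y)$ on $T_x\oplus T_y$. We write $\Phi^\ve(x,y)$ for the restriction to the second summand, so that $\Phi^\ve(x,\bullet)$ is the restriction of $\Phi$ to $\{x\}\times M$. Conversely, a form on $T_y$ is regarded as a form on $T_x\oplus T_y$ by projection.

\begin{Definition}
A smooth closed $(1,1)$-form $\Phi\geq0$ on $X$ is called admissible if $\Phi^\ve(x,\bullet)\in[\omega]$ for all $x$. With $\Box_2$ the Hodge Laplacian acting in the second variable, we then set
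\[
\Phi_t:=\mathrm{e}^{-t\Box_2/2}\Phi,\qquad\Psi_t:=\Phi_t+\frac{\mathrm{e}^{n\kappa t}-1}{n}\,(\tr\Phi_t^\ve)\,\omega_2 .
\]
\end{Definition}

The operator $\Box_2$ is real and preserves bidegrees. It equals $\Id\Id_2^*+\Id_2^*\Id$, where $\Id$ is the differential of $X$ and $\Id_2^*$ the codifferential in the second variable. So $\Phi_t$ is a closed real $(1,1)$-form in the class of $\Phi$, though it need not be nonnegative. The form $\Psi_t$ need not be closed, but we have:

\begin{Proposition}\label{heat}
Let $\Phi$ be admissible.\vspace{1mm}

{\rm a)} One has $\Psi_t\geq0$ for all $t\geq0$. For all $s,t\geq0$ and $(\xi_1,\xi_2)\in T_x\oplus T_y$,
\begin{align}
\Psi_{t+s}(x,y)(\xi_1,\xi_2)=\ &\IE\big[\Psi_t(x,B_s(y))(\xi_1,W_s\xi_2)\big]\nonumber\\
&+\int_0^s\IE\big[\IRR\Psi^\ve_{t+s-u}(x,B_u(y))(W_u\xi_2)\big]\Id u.\label{fk}
\end{align}

{\rm b)} There is a constant $C_1=C_1(n)$ such that for small $t$,
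\[
\Psi_t^\ve\leq\frac{C\Lambda}{t}\,\omega,\qquad \Psi_t\leq\Phi_t+C_1\kappa\Lambda\,\omega_2.
\]

{\rm c)} For small $t$,
\[
\big(\det\Psi_t(x,y)\big)^{\frac1{2n}}\geq\frac12\int_Mp_t(y,y')\big(\det\Phi(x,y')\big)^{\frac1{2n}}\Id y'.
\]
\end{Proposition}

{\it Proof.} a) Fix $x$. We regard $\Phi_t(x,\bullet)$ as a Hermitian form on the bundle $T_x\oplus T^{1,0}M\to M$, which carries the sum of the trivial and the Levi-Civita connection. For a sesquilinear form $\Gamma$ on this bundle put
\[
\ISS\Gamma:=\tfrac12\big(\Gamma(\Ric\,\bullet,\bullet)+\Gamma(\bullet,\Ric\,\bullet)\big),
\]
where $\Ric$ acts as zero on the first summand. In the second variable, the blocks of $\Phi_t$ are functions, $1$-forms and a $(1,1)$-form. The Weitzenb\"ock formulae for these three types (see \cite{NT} for the last one) combine to
\[
\big(\partial_t+\tfrac12\nabla^*\nabla+\ISS\big)\Phi_t=\IRR\Phi_t^\ve-\kappa f_t\,\omega_2,\qquad f_t:=\tr\Phi_t^\ve .
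\]
The trace commutes with the Hodge Laplacian, so $f_t=P_tf_0$. Let $h(t):=(\mathrm{e}^{n\kappa t}-1)/n$. From $h'=\kappa+n\kappa h$, $\ISS\omega_2=\Ric$ and $\IRR\omega=\Ric+n\kappa\omega$ we get
\[
\big(\partial_t+\tfrac12\nabla^*\nabla+\ISS\big)(hf_t\,\omega_2)=h'f_t\,\omega_2+hf_t\,\Ric=\kappa f_t\,\omega_2+\IRR(hf_t\,\omega).
\]
Adding the two equations gives
\begin{align}
\big(\partial_t+\tfrac12\nabla^*\nabla+\ISS\big)\Psi_t=\IRR\Psi_t^\ve.\label{pde}
\end{align}
Now $\frac12\nabla^*\nabla+\ISS$ is a Schr\"odinger operator on a vector bundle, with a smooth Hermitian potential. The covariant Feynman-Kac formula (\cite{DT}; theorem 2.11 in \cite{Gu}) for its semigroup $G_s$ reads
\[
(G_s\Gamma)(y)(\xi_1,\xi_2)=\IE\big[\Gamma(B_s(y))(\xi_1,W_s\xi_2)\big].
\]
For smooth $\Gamma$ this holds at every $y$, because $(G_{s-u}\Gamma)(B_u(y))(\xi_1,W_u\xi_2)$, $0\leq u\leq s$, is a martingale by It\^o's formula. So (\ref{fk}) is Duhamel's formula for (\ref{pde}). Iterating it from $\Psi_0=\Phi\geq0$ expands $\Psi_t$ into a uniformly convergent Dyson series. All of its terms are nonnegative, as $G_s$ and $\IRR$ preserve nonnegativity.\vspace{1mm}

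b) By lemma \ref{lelong} b) we have $0\leq f_t\leq C\Lambda/t$. Both claims follow, since $\Psi^\ve_t\geq 0$ has trace $\mathrm{e}^{n\kappa t}f_t$ and $h(t)\leq2\kappa t$ for small $t$.\vspace{1mm}

c) By a) we have $\Psi_t\geq G_t\Phi$. The function $\det^{1/2n}$ is increasing and concave on nonnegative forms in dimension $2n$. So Jensen's inequality gives
\[
\big(\det\Psi_t(x,y)\big)^{\frac1{2n}}\geq\IE\Big[|\det\mathscr{V}_t|^{\frac1n}\big(\det\Phi(x,B_t(y))\big)^{\frac1{2n}}\Big],
\]
and $|\det\mathscr{V}_t|^{1/n}\geq1-C_Mt\geq1/2$. \eop

From now on $t$ is small, and $\mathrm{K}_x:=\mathrm{K}_{\sqrt t}(x)$. For $y\in\mathrm{K}_x$ let $\tau_{xy}:T_x\to T_y$ be the parallel transport along the minimizing geodesic. For $\xi=(\xi_1,\xi_2)\in T_x\oplus T_x$ we write $\xi^y:=(\xi_1,\tau_{xy}\xi_2)$. To an admissible $\Phi$ we attach the Hermitian forms
\[
A_x(\xi):=\frac1{\vol(\mathrm{K}_x)}\int_{\mathrm{K}_x}\Psi_t(x,y)(\xi^y)\,\Id y,\qquad q_x(\zeta):=tA_x(0,\zeta)
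\]
on $T_x\oplus T_x$ and $T_x$, respectively, and the closed $(1,1)$-forms
\[
\widetilde\Phi:=\Phi_{2t}+(C_1+1)L\,\omega_2\ \text{ on $X$},\qquad\sigma:=\delta^*\widetilde\Phi\ \text{ on $M$}.
\]
Proposition \ref{heat} shows
\begin{align}
0\leq q_x\leq C\Lambda\,\omega,\qquad\widetilde\Phi\geq\Psi_{2t}+L\omega_2\geq L\omega_2,\qquad\sigma\geq L\omega.\label{basic}
\end{align}

\begin{Proposition}\label{lower}
For small $t$, the following inequalities hold for all admissible $\Phi$ and all $x\in M$, $y\in\mathrm{K}_x$, $\xi\in T_x\oplus T_x$, $\zeta\in T_x$:
\begin{align}
A_x(\xi)&\leq C\,\widetilde\Phi(x,y)(\xi^y),\label{low1}\\
A_x(\zeta,\zeta)+\IRR q_x(\zeta)&\leq C\,\sigma_x(\zeta).\label{low2}
\end{align}
\end{Proposition}

{\it Proof.} For $y\in\mathrm{K}_x$ and $\zeta\in T_x$ we compare the two transports through
\[
Y_s(y,\zeta):=\big(W_s\tau_{xy}\zeta-\tau_{xB_s(y)}\zeta\big)1_{\{B_s(y)\in\mathrm{K}_x\}}.
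\]
Note also that by (\ref{gauss}),
\begin{align}
p_s(y,y')\geq\frac{c}{\vol(\mathrm{K}_x)}\quad\text{ for all $y,y'\in\mathrm{K}_x$, $t/4\leq s\leq t$.}\label{near}
\end{align}
There are three steps.\vspace{1mm}

I) {\it For $s\leq t$ one has $\IE|Y_s(y,\zeta)|^2\leq C_Mt^2|\zeta|^2$.}\vspace{1mm}

Proof: Transport $\zeta$ radially from $x$ and multiply with a cut-off function at the scale of the injectivity radius. This gives a smooth vector field $Z$ on $M$, which equals $\tau_{x\bullet}\zeta$ on $\mathrm{K}_x$, has $\mathsf{C}^2$-norm at most $C_M|\zeta|$ and satisfies $\nabla Z(x)=0$. In particular, $|\nabla Z|\leq C_M\Id(x,\bullet)|\zeta|$. By It\^o's formula, $\pa_s^{-1}Z(B_s(y))-Z(y)$ is the sum of a drift of norm at most $C_Ms|\zeta|$ and a martingale with second moment at most
\[
C_M|\zeta|^2\int_0^s\IE\big[\Id(x,B_u(y))^2\big]\Id u\leq C_Mt^2|\zeta|^2.
\]
It remains to use $\|W_s-\pa_s\|\leq C_Ms$.\vspace{1mm}

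II) {\it For $t/2\leq s\leq t$ and $y\in\mathrm{K}_x$ one has}
\begin{align}
\Psi_{t+s}(x,y)(\xi^y)\geq cA_x(\xi)-C_Mt|\xi_2|^2.\label{step2}
\end{align}

Proof: Write $B_s=B_s(y)$. A nonnegative Hermitian form satisfies $\Gamma(u+v)\geq\frac12\Gamma(u)-\Gamma(v)$. So on $\{B_s\in\mathrm{K}_x\}$, proposition \ref{heat} b) gives
\[
\Psi_t(x,B_s)(\xi_1,W_s\tau_{xy}\xi_2)\geq\frac12\Psi_t(x,B_s)(\xi^{B_s})-\frac{C\Lambda}{t}|Y_s(y,\xi_2)|^2.
\]
In (\ref{fk}) we may drop the time integral and the complement of this event, as both contribute nonnegatively. Now (\ref{near}) and I) give (\ref{step2}).

Taking $s=t$ and using (\ref{basic}) to absorb the error term, we obtain (\ref{low1}). Its case $y=x$, $\xi=(\zeta,\zeta)$ is the bound $A_x(\zeta,\zeta)\leq C\sigma_x(\zeta)$.\vspace{1mm}

III) {\it One has $\IRR q_x\leq C\sigma_x$.}\vspace{1mm}

Proof: This time we keep only a part of the time integral in (\ref{fk}). With $B_u=B_u(x)$,
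\begin{align}
\Psi_{2t}(x,x)(\zeta,\zeta)\geq\int_{t/4}^{t/2}\IE\big[\IRR\Psi^\ve_{2t-u}(x,B_u)(W_u\zeta)1_{\{B_u\in\mathrm{K}_x\}}\big]\Id u.\label{gain}
\end{align}
For $y\in\mathrm{K}_x$ let $q_x^y:=q_x\circ\tau_{xy}^{-1}$. For the relevant $u$, (\ref{step2}) with $\xi_1=0$ says that $\Psi^\ve_{2t-u}(x,y)\geq ct^{-1}q_x^y-C_Mt\,\omega$. Since $\IRR$ is linear and preserves nonnegativity,
\[
\IRR\Psi^\ve_{2t-u}(x,y)\geq ct^{-1}\IRR q_x^y-C_Mt\,\omega.
\]
The curvature tensor is smooth and $q_x\leq C\Lambda\omega$. Hence, if $y=B_u\in\mathrm{K}_x$,
\begin{align*}
\IRR q_x^y(W_u\zeta)&\geq\tfrac12\IRR q^y_x(\tau_{xy}\zeta)-C_M|Y_u(x,\zeta)|^2\\
&\geq\tfrac12\IRR q_x(\zeta)-C_M\sqrt t\,|\zeta|^2-C_M|Y_u(x,\zeta)|^2.
\end{align*}
By (\ref{near}), the event $\{B_u\in\mathrm{K}_x\}$ has probability at least $c$. So (\ref{gain}) and I) yield
\[
\Psi_{2t}(x,x)(\zeta,\zeta)\geq c\,\IRR q_x(\zeta)-C_M\sqrt t\,|\zeta|^2.
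\]
For small $t$ the error is again absorbed by (\ref{basic}). This proves (\ref{low2}). \eop

Next, we concentrate a definite part of the volume along the whole diagonal.

\begin{Proposition}\label{conc}
For every small $t$ there is an admissible $\Phi$ in the class $(1+C_1\kappa\Lambda)[\omega_1]+[\omega_2]$ such that
\[
\det q_x\geq\frac{cV}{L^n}\quad\text{ for all $x\in M$.}
\]
\end{Proposition}

{\it Proof.} Fix $t$. For admissible $\Phi$ let $F_\Phi(x):=(\det q_x)^{1/n}$. This is a continuous function of $x$. It is concave in $\Phi$, because $q_x$ is linear in $\Phi$. Let $\mathscr{C}$ be the convex set of admissible forms in the class $(1+C_1\kappa\Lambda)[\omega_1]+[\omega_2]$. We first bound averages of $F_\Phi$ and then argue by duality.\vspace{1mm}

I) {\it There is a number $m=c(n)V^{1/n}/L>0$ with the following property: for every smooth $w>0$ with $\int_Mw\,\Id x=1$ there is a K\"ahler form $\Phi\in[\omega_1+\omega_2]$ with $\int_MF_\Phi w\,\Id x\geq2m$.}\vspace{1mm}

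Proof: The smooth positive function $V^2w(x)p_t(x,y)$ has integral $V^2=\vol(X)$. By Yau's theorem \cite{Yau} there is a K\"ahler form $\Phi\in[\omega_1+\omega_2]$ with
\[
\det\Phi(x,y)=V^2w(x)p_t(x,y).
\]
Proposition \ref{heat} c), (\ref{gauss}) and (\ref{near}) give $\det\Psi_t(x,y)\geq cV^2w(x)t^{-n}$ for $y\in\mathrm{K}_x$. By the concavity of $\det^{1/2n}$, the same lower bound holds for $\det A_x$.

Let $(e_a)$ be a unitary basis of $T_x$. The basis $(e_a,e_a)$, $(0,e_a)$ of $T_x\oplus T_x$ arises from a unitary one by a transformation of determinant $1$. Fischer's inequality in this basis and (\ref{low2}) show that
\[
\det A_x\leq C\det\sigma_x\cdot t^{-n}\det q_x.
\]
Therefore $\det q_x\geq cV^2w(x)/\det\sigma_x$. The form $\sigma$ is closed and lies in the class $(2+(C_1+1)L)[\omega]$, so $\int_M\det\sigma_x\,\Id x\leq CL^nV$. Jensen's inequality for the probability measure $w\,\Id x$ now gives
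\[
\int_MF_\Phi w\,\Id x\geq cV^{\frac2n}\int_M\Big(\frac{\det\sigma}{w}\Big)^{-\frac1n}w\,\Id x\geq cV^{\frac2n}\Big(\int_M\det\sigma\,\Id x\Big)^{-\frac1n}\geq\frac{cV^{\frac1n}}{L}.
\]

II) {\it For every Borel probability measure $\mu$ on $M$ there is a $\Phi^\sharp\in\mathscr{C}$ with $\int_MF_{\Phi^\sharp}\Id\mu\geq3m/2$.}\vspace{1mm}

Proof: Let $0<s\leq t$, and let $\Phi$ be given by I) for the weight $w:=\int_Mp_s(x,\bullet)\mu(\Id x)$. With $\Box_1$ the Hodge Laplacian in the \emph{first} variable, put
\[
\Phi^\sharp:=\mathrm{e}^{-s\Box_1/2}\Phi+C_1\kappa\Lambda\,\omega_1.
\]
The restrictions of $\Phi$ to the slices $M\times\{y\}$ also lie in $[\omega]$. So proposition \ref{heat} a) and b) apply with the two factors interchanged and show $\Phi^\sharp\geq0$. Thus $\Phi^\sharp\in\mathscr{C}$.

The block $\Phi^\ve$ has degree zero in the first variable, so
\[
(\Phi^\sharp)^\ve(x,\bullet)=\int_Mp_s(x,x')\Phi^\ve(x',\bullet)\,\Id x'.
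\]
Moreover, $\Psi_t^\ve(x,\bullet)$ is a linear function of $\Phi^\ve(x,\bullet)$ alone. Hence the form $q^\sharp$ attached to $\Phi^\sharp$ is $q^\sharp_x=\int_Mp_s(x,x')q_{x',x}\,\Id x'$, where, with $\Psi_t$ attached to $\Phi$,
\[
q_{x',x}(\zeta):=\frac{1}{\vol(\mathrm{K}_x)}\int_{\mathrm{K}_x}t\,\Psi_t^\ve(x',y)(\tau_{xy}\zeta)\,\Id y,\qquad\zeta\in T_x.
\]
We have $0\leq t\Psi_t^\ve\leq C\Lambda\omega$, and the averaging kernel depends continuously on $x$ in the $\mathsf{L}^1$-sense. So the functions $x\mapsto(\det q_{x',x})^{1/n}$ have a common bounded modulus of continuity $\varpi$. It depends on $M$ and $t$, but not on $x'$ or $\Phi$, and in particular not on $s$. Since $q_{x',x'}=q_{x'}$, the concavity of $\det^{1/n}$ gives
\[
F_{\Phi^\sharp}(x)\geq P_sF_\Phi(x)-\int_Mp_s(x,x')\varpi(\Id(x,x'))\,\Id x'.
\]
We choose $s$ so small that the last integral is at most $m/2$ for all $x$. The claim follows, as $\int_MP_sF_\Phi\,\Id\mu=\int_MF_\Phi w\,\Id x\geq2m$.\vspace{1mm}

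III) {\it There is a $\Phi\in\mathscr{C}$ with $F_\Phi>m$ everywhere.}\vspace{1mm}

Proof: Otherwise the convex subsets
\[
\mathscr{K}:=\{f\,|\,f\leq F_\Phi\text{ for some $\Phi\in\mathscr{C}$}\},\qquad\mathscr{U}:=\{g\,|\,g>m\}
\]
of $\mathsf{C}(M,\mathbb{R})$ are disjoint. As $\mathscr{U}$ is open, the Hahn-Banach theorem gives a signed measure $\mu\neq0$ with $\int f\,\Id\mu\leq\int g\,\Id\mu$ for all $f\in\mathscr{K}$, $g\in\mathscr{U}$. The set $\mathscr{U}$ is stable under adding nonnegative functions, so $\mu\geq0$, and we may assume $\mu(M)=1$. Letting $g\searrow m$ shows $\int F_\Phi\,\Id\mu\leq m$ for all $\Phi\in\mathscr{C}$. This contradicts II). \eop

We can now estimate the Thom form.\vspace{2mm}

{\it Proof of theorem \ref{key}.} Let $t$ be small and take $\Phi$ from proposition \ref{conc}. By (\ref{basic}), the closed form $\widetilde\Phi+\pi_1^*\sigma$ is at least $\omega_1+\omega_2$. Its class is $a_1[\omega_1]+a_2[\omega_2]$ with $1\leq a_j\leq CL$. We set $a:=\max(a_1,a_2)$ and
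\[
\Omega:=\widetilde\Phi+\pi_1^*\sigma+(a-a_1)\omega_1+(a-a_2)\omega_2.
\]
Let $\Theta$ be the Thom form (\ref{mq}) on $U=\{\Id(x,y)<\sqrt t\}$. It suffices to show that
\begin{align}
|\Theta|_\Omega(x,y)\leq\frac{C}{\det q_x}\quad\text{ for all $(x,y)=(x,\exp_xv)\in U$.}\label{goal}
\end{align}
Choose a real orthonormal basis $\varepsilon_1,\dots,\varepsilon_{2n}$ at $x$ with $\varepsilon_{2j}=J\varepsilon_{2j-1}$, such that the unitary basis $e_j=(\varepsilon_{2j-1}-\mathrm{i}\varepsilon_{2j})/\sqrt2$ diagonalizes $q_x$. Put $q_j:=q_x(e_j)$ and $\lambda_{2j-1}:=\lambda_{2j}:=q_j$. These numbers lie in $(0,C\Lambda]$. We claim that the factors which occur in (\ref{mq}) satisfy
\begin{align}
\Big|\frac{\nabla v^\alpha}{\sqrt t}\Big|_\Omega\leq\frac{C}{\sqrt{\lambda_\alpha}},\qquad|\pi_1^*R_{\alpha\beta}|_\Omega\leq\frac{C}{\sqrt{\lambda_\alpha\lambda_\beta}}.\label{factors}
\end{align}
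Every monomial in (\ref{mq}) contains each index $\alpha\in\{1,\dots,2n\}$ exactly once, and $\prod_\alpha\sqrt{\lambda_\alpha}=\det q_x$. So (\ref{factors}) implies (\ref{goal}).

For the first bound in (\ref{factors}), note that proposition \ref{lower} gives
\begin{align}
t^{-1}q_x(\xi_2-\xi_1)=A_x(0,\xi_2-\xi_1)\leq2A_x(\xi)+2A_x(\xi_1,\xi_1)\leq C\,\Omega(\xi^y)\label{across}
\end{align}
for all $\xi\in T_x\oplus T_x$. A real tangent vector $(\dot x,\dot y)$ at $(x,y)$ corresponds to the Jacobi field along $s\mapsto\exp_x(sv)$, $0\leq s\leq 1$, with boundary values $\dot x$ and $\dot y$. Its initial derivative is $\nabla v(\dot x,\dot y)$. As $|v|^2<t$, the Jacobi equation shows
\[
\big|\nabla v(\dot x,\dot y)-(\tau_{xy}^{-1}\dot y-\dot x)\big|\leq C_Mt\,(|\dot x|+|\dot y|).
\]
Combining this with (\ref{across}) and $\Omega\geq\omega_1+\omega_2$, we get
\[
|\nabla v^\alpha/\sqrt t|_\Omega\leq C\lambda_\alpha^{-1/2}+C_M\sqrt t.
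\]
Since $\lambda_\alpha\leq C\Lambda$, the second term is bounded by the first one for small $t$.

For the second bound, fix $\zeta\in T_x$. By (\ref{bk}), the Hermitian matrix
\[
h_{jk}:=R(\zeta,\bar\zeta,e_j,\bar e_k)+\kappa|\zeta|^2\delta_{jk}
\]
is nonnegative. By (\ref{defR}) and (\ref{low2}) it satisfies $\sum_jq_jh_{jj}=\IRR q_x(\zeta)\leq C\sigma_x(\zeta)$. Hence $|h_{jk}|\leq\sqrt{h_{jj}h_{kk}}\leq C\sigma_x(\zeta)/\sqrt{q_jq_k}$. In addition, (\ref{basic}) gives $q_j\kappa|\zeta|^2\leq C\kappa\Lambda|\zeta|^2\leq C\sigma_x(\zeta)$. Altogether,
\[
|R(\zeta,\bar\zeta,e_j,\bar e_k)|\leq\frac{C\sigma_x(\zeta)}{\sqrt{q_jq_k}}.
\]
Let $\alpha\in\{2j-1,2j\}$ and $\beta\in\{2k-1,2k\}$. Then $R_{\alpha\beta}$ is a real $(1,1)$-form, whose Hermitian form is, up to sign, the real or the imaginary part of $\zeta\mapsto R(\zeta,\bar\zeta,e_j,\bar e_k)$. As $\pi_1^*\sigma\leq\Omega$, this proves (\ref{factors}). \eop

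Theorem \ref{key} is a pointwise bound, whereas (\ref{sharper}) used only the $\mathsf{L}^2$-norm of $\Theta$. We close with a consequence of the pointwise bound. For $u\in H^k(M,\IC)$, let $\|u\|_*^2$ be the mean value over $M$ of the squared norm of its harmonic representative.

\begin{Corollary}
For all cohomology classes $u,v$ of pure degree one has
\[
\|u\cup v\|_*\leq C(n)\cosh(\sqrt\kappa D)^{2n}\|u\|_*\|v\|_*.
\]
\end{Corollary}

{\it Proof.} Let $k\leq2n$ be the degree of $u\cup v$. Let $w$ be the class obtained by applying $\bar*$ to its harmonic representative, so that $\|w\|_*=\|u\cup v\|_*$. Let $z$ and $z'$ be the $\Omega$-harmonic representatives of $\pi_1^*u\cup\pi_2^*v$ and $\pi_1^*w$. Proposition \ref{facts} a) and scaling give
\[
\|z\|_\Omega=a^{n-k/2}V\|u\|_*\|v\|_*,\qquad\|z'\|_\Omega=a^{k/2}V\|w\|_*.
\]
Hence, by (\ref{thom}) and theorem \ref{key},
\[
V\|u\cup v\|_*^2=\int_Uz\wedge z'\wedge\Theta\leq CL^{2n}V\|u\|_*\|v\|_*\|w\|_*,
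\]
and lemma \ref{lelong} a) applies. \eop

\appendix

\section{Proof of lemma \ref{lelong}}\label{appA}

a) In a chart, a small multiple of a cut-off of $\log|z|^2$ is $\omega$-plurisubharmonic, so $\Lambda>0$. Since (\ref{bk}) remains true if $\kappa$ is increased, and $L=1$ if $\kappa=0$, we may assume $\kappa>0$ for the other claims. We use the comparison argument behind Liu's three circle theorem \cite{Liu1}. Put
\[
\mathrm{sn}(r):=\frac{\sinh(\sqrt\kappa r)}{\sqrt\kappa},\qquad S(r):=\int_0^r\mathrm{sn}=\frac{\cosh(\sqrt\kappa r)-1}{\kappa}.
\]
We have to show $\Lambda\leq S(D)$. Assume that $\nu(\psi,x)>S(D)$ for some $\psi$ and $x$, and pick $\theta>1$ and $\lambda$ with $\theta S(D)<\lambda<\nu(\psi,x)$. Let $f$ be a primitive of $2(\lambda-\theta S)/\mathrm{sn}$ on $(0,\infty)$. Then $f'>0$ on $(0,D]$, one has $f(r)=\lambda\log r^2+O(1)$ near $0$, and
\[
f''+\frac{\mathrm{sn}'}{\mathrm{sn}}f'=-2\theta.
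\]
The upper semicontinuous function $\psi-f(\Id(x,\bullet))$ tends to $-\infty$ at $x$. So it attains its maximum at some $y\neq x$.

Let $\gamma:[0,r]\to M$ be a minimizing unit speed geodesic from $x$ to $y$. For $0<\epsilon<r$, the function $\rho:=\epsilon+\Id(\gamma(\epsilon),\bullet)$ is smooth near $y$ and touches $\Id(x,\bullet)$ from above at $y$. Thus $\psi-f(\rho)$ has a local maximum at $y$. The sub-mean value inequality on holomorphic discs then gives $\omega+\ddb f(\rho)\geq0$ at $y$. On the unit vector $(\dot\gamma-\mathrm{i}J\dot\gamma)/\sqrt2$ this reads
\[
1+\tfrac12\big(f''(r)+f'(r)\,\mathrm{Hess}\,\rho\,(J\dot\gamma,J\dot\gamma)\big)\geq0.
\]
The field $J\dot\gamma$ is parallel, and by (\ref{bk}) the plane spanned by $\dot\gamma$ and $J\dot\gamma$ has sectional curvature at least $-\kappa$. The second variation formula for the field $s\mapsto\mathrm{sn}(s-\epsilon)J\dot\gamma(s)/\mathrm{sn}(r-\epsilon)$ therefore gives
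\[
\mathrm{Hess}\,\rho\,(J\dot\gamma,J\dot\gamma)\leq\frac{\mathrm{sn}'(r-\epsilon)}{\mathrm{sn}(r-\epsilon)}.
\]
Letting $\epsilon\searrow0$ we arrive at $1-\theta\geq0$, a contradiction.\vspace{2mm}

b) We first show that there are $C_2=C_2(n)$ and $r_0=r_0(M,J,\omega)>0$ with
\begin{align}
\int_{\mathrm{K}_r(y)}\tr\eta\ \Id x\leq C_2\Lambda r^{2n-2}\quad\text{ for all $r\leq r_0$, $y\in M$ and all $\eta$ as in b).}\label{mass}
\end{align}
If this fails for a given $C_2$, there are $r_j\to0$, $y_j\to y$ and $\eta_j$ which violate the inequality. All $\eta_j$ have the mass $\int_M\tr\eta_j\,\Id x=nV$. So we may assume that they converge weakly to a closed positive current $\eta_\infty=\omega+\ddb\psi$.

Take holomorphic coordinates $z$ centered at $y$ in which $\beta:=\ddb|z|^2$ satisfies $\beta/2\leq\omega\leq2\beta$. For a closed positive $(1,1)$-current $\eta$, Lelong's theorem says that
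\[
N(\eta,z_0,r):=r^{2-2n}\int_{|z-z_0|\leq r}\eta\wedge\beta^{n-1}
\]
is nondecreasing in $r$. Its limit as $r\searrow0$ is a dimensional multiple of the Lelong number of a local potential at $z_0$ (see chapter III in \cite{De2}). As $\Lambda>0$, we can fix $\rho>0$ with $N(\eta_\infty,0,2\rho)\leq C\Lambda$. The mass of a compact set is upper semicontinuous under weak convergence, so for large $j$,
\begin{align*}
r_j^{2-2n}\int_{\mathrm{K}_{r_j}(y_j)}\tr\eta_j\,\Id x&\leq CN(\eta_j,y_j,r_j)\leq CN(\eta_j,y_j,\rho)\\
&\leq CN(\eta_j,0,2\rho)\leq C\Lambda.
\end{align*}
This is a contradiction once $C_2$ exceeds the last constant, which proves (\ref{mass}).

Now we split the integral $P_t(\tr\eta)(y)$ into the ball $\mathrm{K}_{\sqrt t}(y)$, dyadic annuli inside $\mathrm{K}_{r_0}(y)$, and the complement of $\mathrm{K}_{r_0/2}(y)$. By (\ref{gauss}) and (\ref{mass}),
\[
P_t(\tr\eta)(y)\leq\frac{C\Lambda}{t}\sum_{k\geq0}2^{k(2n-2)}\mathrm{e}^{-c4^k}+CVt^{-n}\mathrm{e}^{-cr_0^2/t}.
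\]
For small $t$ the right-hand side is at most $C\Lambda/t$. \eop

\section{Some facts on Hodge norms, Thom forms and determinants}

The following classical statements have been used above.

\begin{Proposition}\label{facts}
{\rm a)} Let $\Omega$ and $\Omega'$ be cohomologous K\"ahler forms on a compact complex manifold, and consider a cohomology class with coefficients in a flat unitary bundle. If $u$ is its $\Omega$-harmonic and $u'$ its $\Omega'$-harmonic representative, then $\|u\|_\Omega=\|u'\|_{\Omega'}$.\vspace{1mm}

{\rm b)} Let $\sqrt t$ be smaller than the injectivity radius of $M$. Identify the tube $U=\{\Id(x,y)<\sqrt t\}$ with the disc bundle $\{|v|<\sqrt t\}$ in the real tangent bundle by $y=\exp_xv$. In a local oriented orthonormal frame, let $R_{\alpha\beta}$ be the curvature $2$-forms, and let $\nabla v^\alpha$ be the components of the covariant differential of the tautological section $v$. Then there are smooth functions $f_I$ with compact support in $[0,1)$, which depend only on $n$ and $I$, such that
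\begin{align}
\Theta=\sum_{I}f_I\Big(\frac{|v|^2}{t}\Big)\,\mathrm{Pf}\big((\pi_1^*R_{\alpha\beta})_{\alpha,\beta\in I}\big)\wedge\bigwedge_{\alpha\notin I}\frac{\nabla v^\alpha}{\sqrt t}\label{mq}
\end{align}
is independent of the frame and is a Thom form of the diagonal. Here $I$ runs through the subsets of $\{1,\dots,2n\}$ of even cardinality.\vspace{1mm}

{\rm c)} On nonnegative Hermitian $N\times N$ matrices, $\det^{1/N}$ is increasing and concave (Minkowski). If such a matrix is written in $2\times2$ block form, then its determinant is at most the product of the determinants of the diagonal blocks (Fischer).
\end{Proposition}

{\it Proof.} a) The K\"ahler identities are local, so they hold with flat unitary coefficients, and so do the Hodge and Lefschetz decompositions (see chapter 6 in \cite{Vo}). Write $u$ as an orthogonal sum of terms $\Omega^j\wedge u_{j}^{p,q}$ with $u_j^{p,q}$ harmonic, primitive and of type $(p,q)$. The classes $[u_j^{p,q}]$ are determined by $[u]$, $[\Omega]$ and the complex structure. If $N$ is the complex dimension, then Weil's formula for the Hodge star gives
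\[
\|\Omega^j\wedge u_j^{p,q}\|^2_\Omega=\gamma(N,p,q,j)\int u_j^{p,q}\wedge\overline{u_j^{p,q}}\wedge\Omega^{N-p-q},
\]
with a universal constant $\gamma(N,p,q,j)$, where the coefficients are paired by the Hermitian structure. The right-hand side depends only on cohomology classes.\vspace{1mm}

b) This is the Mathai-Quillen form \cite{MQ}, constructed with a compactly supported function in place of the Gaussian (see section 1.6 in \cite{BGV}) and pulled back by $v\mapsto v/\sqrt t$. It is closed and has fiber integral $1$, which implies (\ref{thom}).\vspace{1mm}

c) See section 7.8 in \cite{HJ}. \eop

\end{document}
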